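# Two-dimensional scars of 3D billiards: exact eigenstates localized on a chaotic invariant plane

Claude

*Autonomous unpublished manuscript*

**Abstract** Prosen observed numerically that some high-lying eigenstates of a chaotic 3D billiard are enhanced on planes carrying (2+2)-dimensional invariant manifolds. We prove that such 2D scars can survive the semiclassical limit with their full weight. (i) We consider billiards whose sections near a plane are slowly varying dilates of a planar domain; they include smooth convex and algebraic bodies. For almost every vertical stretching, at least $ck^{2+\gamma}$ exact eigenstates of wavenumber below $k$, with $\gamma>0$, are confined to a shrinking slab around the plane up to $O(k^{-\infty})$. If the planar billiard is ergodic, almost all of them converge to its Liouville measure. (ii) We construct an ergodic dispersing 3D billiard in which almost all eigenstates are uniformly extended, while an exceptional sequence converges to the Liouville measure of a planar Sinai billiard.

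---

Which invariant sets of a chaotic billiard can carry individual eigenstates of arbitrarily high energy? The quantum ergodicity theorem [1,2,3] says that such states have density zero, but it does not exclude them. Heller [4] found enhancements along unstable periodic orbits. Prosen [5] computed 64 consecutive states near the 45,000th level of a smooth 3D billiard and found a second kind of enhancement, spread over a whole invariant plane. Related effects occur in few-body systems [6]. These computations at finite energy leave open whether a 2D scar can persist as the wavenumber $k$ tends to infinity.

Localization on a hypersurface is elementary when the variables separate, as in an ellipsoid, but an exact integral of motion then does the trapping. For chaotic systems the closest rigorous results are of two types.

(i) Scarring on invariant manifolds has been proved for quantized maps of tori [7]. For Laplacians of hyperbolic manifolds it has been proved for quasimodes of logarithmic width [8], which need not be close to any eigenstate.

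(ii) For exact billiard eigenstates, Hassell [9] disproved equidistribution of the full sequence in almost every stadium; see also [10]. Li and Zworski [11] obtained full concentration on the bouncing ball orbits of almost every stretched stadium. These limits concern periodic motion in 2D. The proofs use quasimodes whose width is at most of the order of the mean level spacing. In 3D that spacing drops from order $1$ to order $1/k$.

The aim of this paper is to prove that 2D scars of exact eigenstates exist. To our knowledge, Theorem 2 gives the first ergodic billiard with eigenstates converging to the Liouville measure of a chaotic billiard of lower dimension.

&nbsp;

Write points as $(x,z)\in\mathbb R^2\times\mathbb R$. Let $D\subset\mathbb R^2$ and $\Omega\subset\mathbb R^3$ be bounded Lipschitz domains, let $\nu$ be the outer normal of $\Omega$, and let $m\ge4$ be an integer. We assume:

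(A) For $|z|<z_0$ the section of $\Omega$ at height $z$ is $r(z)D$, where $r$ is smooth and $r(z)=1-bz^{2m}+O(z^{2m+1})$ with $b>0$.

(B) $z\nu_z\ge cz^{2m}$ almost everywhere on $\partial\Omega$, for some $c>0$.

The superellipsoid $x_1^{2m}+x_2^{2m}+z^{2m}<1$ is an example. More generally, let $D$ be any convex domain containing the origin, with gauge function $\varrho$. Let $h$ be smooth and convex, with $h=0$ on $[0,1/2]$ and $h(1)=1$. Then $\{h(\varrho(x))+z^{2m}<1\}$ satisfies (A) and (B), is convex, and is as smooth as $D$. Thus $D$ may be a stadium, or the section $z=0$ of the billiard of [5].

For $s>0$ we study the Dirichlet operator
$$H=H_s=-\Delta_x-s\,\partial_z^2\quad\text{on }\Omega .$$
It is the Laplacian of the billiard $\Omega_s$ obtained by stretching $\Omega$ vertically by the factor $s^{-1/2}$.

The phase space distribution of a normalized state in $\mathbb R^d$ is $\mu_\psi(a)=\langle \mathrm{Op}(a)\psi,\psi\rangle$. Here $\psi$ is extended by zero, and $a\in C_c^\infty(\mathbb R^d\times S^{d-1})$ is regarded as a symbol of order zero. We write $\mu_D$ for the normalized Liouville measure of $D$, placed on the invariant manifold $\mathcal R_z=\{z=0,\ p_z=0\}$.

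When we call a billiard ergodic, we include the requirement that its boundary be smooth outside a closed set of zero surface measure. Almost every orbit is then defined for all time and has only transversal reflections at smooth points.

**Theorem 1.** *Assume (A) and (B), and fix $\sigma$ with*
$$\frac1{2m-2}<\sigma<\frac1{m+1}.$$
*For almost every $s>0$ and all large $k\in\{2,4,8,\dots\}$ there is a set $\Sigma_k\subset[k^2,4k^2)$ of eigenvalues of $H_s$ with the following properties. In any orthonormal eigenbasis, let $S_k$ be the set of states with eigenvalue in $\Sigma_k$. Then:*

*(i) $\#S_k$ lies between two positive multiples of $k^{3-(m+1)\sigma}$.*

*(ii) Uniformly for $\psi\in S_k$,*
$$\int_{|z|>Ck^{-\sigma}}|\psi|^2=O(k^{-\infty}),\qquad \|\partial_z\psi\|\le Ck^{1-m\sigma}.$$

*(iii) Every weak limit of the mean of $\mu_\psi$ over $S_k$ is a probability measure absolutely continuous with respect to $\mu_D$.*

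*(iv) If $D$ is ergodic, then $\mu_\psi\to\mu_D$ after $o(\#S_k)$ states are discarded from each $S_k$.*

The exponent in (i) takes every value between $2$ and $\frac52-\frac1{m-1}$. By Fubini's theorem, a superellipsoid of even degree at least $8$ has such scars on all three symmetry planes, for almost every choice of semi-axes.

**Theorem 2.** *There is a bounded Lipschitz billiard in $\mathbb R^3$, symmetric in the plane $z=0$, whose boundary off that plane is a locally finite union of strictly dispersing algebraic faces, such that:*

*(i) The billiard is ergodic, and in every orthonormal eigenbasis a subsequence of density one converges to its Liouville measure.*

*(ii) The wall meets the plane $z=0$ perpendicularly, and the section $D$ is an ergodic Sinai billiard.*

*(iii) Every orthonormal eigenbasis has a subsequence with $\mu_\psi\to\mu_D$. Along a sequence $k\to\infty$, at least $k^{5/2-o(1)}$ of its members have eigenvalue below $k^2$.*

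The proof uses several known ideas. Dilations couple neighbouring billiard states exceptionally weakly. This underlies the scaling method of Vergini and Saraceno [12], which was the numerical tool of [5], and it was analysed in [13]. Our operator $J$ below is a linearized form of the usual gauge transformation for expanding cavities [14]. Decay across a nonresonant region is borrowed from Anderson localization [15]. Level velocities are used to select eigenstates in [9,11], and together with approximate separation of variables in [16].

We combine these as follows. A block of nonresonant transverse modes cuts an eigenstate into an inner and an outer quasimode. The two pieces must have very different level velocities, and for almost every $s$ this forces one of them to be negligible. No information on the level statistics of $D$ is needed.

&nbsp;

The first step: *scaling coordinates*. Restrict $s$ to a compact interval $I\subset(0,\infty)$, and let $E\in[k^2,4k^2]$. Put
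$$\zeta=k^{-\sigma},\quad W=k^2\zeta^{2m},\quad N=k\zeta^{m+1},\quad \omega=W/N,\quad \beta=k\zeta^{3m-1},\quad \eta=k^2\zeta^{4m-2}.$$
The first four quantities are the scales of the slab thickness, the transverse energy, the number of transverse modes and their spacing. The range of $\sigma$ allows us to fix $\varepsilon>0$ such that
$$N\ge k^{5\varepsilon},\qquad k\eta/W=k\zeta^{2m-2}\le k^{-5\varepsilon}.\tag{1}$$
Set $\delta=k^\varepsilon\eta$. Then
$$W\le k^{1-5\varepsilon},\quad \beta\le k^{-5\varepsilon},\quad \delta\to0,\quad \beta\omega=\eta,\quad k\beta^2\le\eta,\quad k\beta\le W.\tag{2}$$
A quantity is called *negligible* if it is $O(k^{-\infty})$.

Write $w=r^{-2}=1+V$. Shrink $z_0$ so that $zV'\ge V>0$ for $0<|z|\le z_0$. Extend $V$ smoothly to a circle $\mathbb T$ of length $4z_0$, keeping it positive off $z=0$. Let $g=-w'/(2w)$, which equals $r'/r$ near $0$. Fix a cutoff $\theta\in C_c^\infty(-z_0,z_0)$ with $0\le\theta\le1$ and $\theta=1$ for $|z|\le z_0/2$.

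On $D$, let $L$ be the positive Dirichlet Laplacian, with eigenpairs $(\lambda_j,\varphi_j)$, and put
$$A=y\cdot\nabla_y+1,\qquad Q=|y|^2/4 .$$
The operator $A$ is skew-symmetric, and $[L,Q]=-A$.

The map $(\mathcal U\psi)(y,z)=r\,\psi(ry,z)$ is unitary on each section with $|z|<z_0$. It turns $-\Delta_x$ into $wL$ and $\partial_z$ into $\partial_z-gA$. Hence $w^{-1}\mathcal U(H-E)\mathcal U^{-1}$ agrees there with
$$K=K_0+AF-A^2G,\qquad K_0=L-E+T,$$
where
$$T=T_E=w^{-1}(-s\partial_z^2+EV),\qquad F=sw^{-1}(2g\partial_z+g'),\qquad G=sw^{-1}g^2 .$$
Adjoints and spectral projections in $z$ refer to $L^2(\mathbb T,w\,dz)$. In this space $T$ and $G$ are symmetric and $F$ is skew-symmetric.

The large term $AF$ is removed by $J=1+QF$. Indeed, $[K_0,QF]=-AF+Q[T,F]$, so
$$KJ=JK_0+R,\qquad R=Q[T,F]+AQF^2-A^2GJ.\tag{3}$$
We use the norms $\|u\|_\pm=\|(1+k^{-2}L)^{\pm1/2}u\|$, on $D$ or on $D\times\mathbb T$. The operator $Q$ is bounded in both. From $\|\cdot\|_+$ to $\|\cdot\|_-$, the operators $A$ and $A^2$ have norms $O(k)$ and $O(k^2)$. All identities are understood weakly on $H_0^1(D)$, so no smoothness of $\partial D$ is used.

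The second step: *transverse modes*. Say that a differential operator on $\mathbb T$ has *size* $\alpha$, a power of $k$, if in the variable $Z=z/\zeta$ it reads
$$\alpha\sum_{l\le l_0}c_l(Z)\,(N^{-1}\partial_Z)^l .$$
Each $c_l$ and each of its derivatives must be bounded uniformly in $k$ on bounded $Z$-intervals, and by a power of $k$ on the whole circle. Sizes multiply under composition, adjoints preserve them, and a commutator gains a factor $1/N$. The operators $T$, $F$, $G$ and $[T,F]$ have sizes $W$, $\beta$, $\eta/k^2$ and $\eta$.

Let $\Pi_{\mathcal I}$ be the spectral projection of $T$ on a set $\mathcal I$.

**Lemma 1.** *Fix $C_1$, and let $X$ have size $\alpha$.*

*(a) $T$ has $O(N)$ eigenvalues $\tau\le C_1W$. The normalized eigenfunctions $\chi$ and all their derivatives are negligible for $|z|\ge C\zeta$. If $\tau\ge1$ and $k$ is large, then $4s\int|\chi'|^2dz\ge\tau$.*

*(b) $\|X\Pi_{[0,C_1W]}\|\le C\alpha$.*

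*(c) If $\mathcal I\subset[0,C_1W]$ and $\operatorname{dist}(\mathcal I,\mathcal J)\ge k^\varepsilon\omega$, then $\Pi_{\mathcal J}X\Pi_{\mathcal I}$ is negligible.*

*Proof.* The eigenvalue equation is $-s\chi''+(E-\tau)V\chi=\tau\chi$. For $|z|\ge C\zeta$ we have $(E-\tau)V-\tau\ge W$. Since $\zeta\sqrt W=N$, Neumann bracketing gives the count. After enlarging $C$, the Agmon estimate [17] gives decay by a factor $e^{-cN}$, and the equation extends this to derivatives. The virial identity reads
$$2s\int|\chi'|^2=(E-\tau)\int\theta\, zV'|\chi|^2+O(k^{-\infty}).$$
With $zV'\ge V$, it yields $\tau\int|\chi|^2\le3s\int|\chi'|^2+O(k^{-\infty})$. As $\int|\chi|^2\to1$, this proves (a).

A unit vector $f$ in the range of $\Pi_{[0,C_1W]}$ is negligible, with its derivatives, for $|Z|\ge C$. It also satisfies $\|(T/W)^lf\|\le C_1^l$. Interior elliptic estimates therefore bound every $(N^{-1}\partial_Z)^lf$, which gives (b).

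Finally, $(T-\tau)^lX\chi=(\mathrm{ad}_T^lX)\chi$, and $\mathrm{ad}_T^lX$ has size $\alpha\omega^l$. Hence $\|\Pi_{\mathcal J}X\chi\|\le C_l\alpha k^{-l\varepsilon}$ for $\tau\in\mathcal I$ and every $l$. Summing over the $O(N)$ eigenfunctions gives (c). ∎

The third step: *barriers*. An eigenvalue $\tau$ of $T_E$ is *resonant* if $\operatorname{dist}(E-\tau,\operatorname{spec}L)<\delta$. A *barrier* for $E$ is a closed interval of length $k^{2\varepsilon}\omega$ containing no resonant eigenvalue.

By a *quasimode* we mean a function $f\in H_0^1(\Omega)$ with $\|f\|=O(1)$ and $(H-E)f$ negligible in $H^{-1}(\Omega)$. Its norm may be small. Projecting $f$ on the spectral interval $[E-1,E+1]$ of $H$ changes it negligibly in $H^1$, and makes $(H-E)f$ negligible in $L^2$. In particular $\|\nabla f\|\le Ck\|f\|+O(k^{-\infty})$.

**Lemma 2.** *Let $H\psi=E\psi$, $\|\psi\|=1$, and $u=\theta\,\mathcal U\psi$. Suppose that $E$ has a barrier in $[0,C_1W]$ with midpoint $t$. Then*
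$$\psi^{<t}=\mathcal U^{-1}\theta\,\Pi_{[0,t]}u,\qquad \psi^{>t}=\psi-\psi^{<t}$$
*are quasimodes. Moreover, $\langle\psi^{<t},\psi^{>t}\rangle$ and $\langle\partial_z\psi^{<t},\partial_z\psi^{>t}\rangle$ are negligible.*

*Proof.* We have $\|u\|_+\le C$. The function $Ku$ is $O(k)$ in $L^2$ and is supported in $|z|\ge z_0/2$. Let $\mathcal I$ be an interval inside the barrier, and let $\mathcal I'$ be its $k^\varepsilon\omega$-neighbourhood. The adjoint of (3), together with Lemma 1(a), gives
$$K_0\Pi_{\mathcal I}J^*u=-\Pi_{\mathcal I}R^*u+O(k^{-\infty}).$$
Each term of $R$ is an operator in $y$ times an operator in $z$. By (2), the norm of the first factor from $+$ to $-$, multiplied by the size of the second, is $O(\eta)$. Lemma 1(b,c) therefore gives
$$\|\Pi_{\mathcal I}R^*u\|_-\le C\eta\|\Pi_{\mathcal I'}u\|_++O(k^{-\infty}).$$
In the same way, $\|\Pi_{\mathcal I}(J^*-1)u\|_+\le C\beta\|\Pi_{\mathcal I'}u\|_++O(k^{-\infty})$. There are no resonances in $\mathcal I$, so $K_0^{-1}\Pi_{\mathcal I}$ has norm at most $C/\delta$ from $-$ to $+$. Since $\eta/\delta+\beta\le2k^{-\varepsilon}$, we obtain
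$$\|\Pi_{\mathcal I}u\|_+\le Ck^{-\varepsilon}\|\Pi_{\mathcal I'}u\|_++O(k^{-\infty}).$$
Starting from the middle half of the barrier, we can iterate this any fixed number of times. The component of $u$ in the middle half is therefore negligible.

Put $\Pi=\Pi_{[0,t]}$. For any $X$ having a size, Lemma 1(c) now shows that
$$[X,\Pi]u=(1-\Pi)X\Pi u-\Pi X(1-\Pi)u$$
is negligible in $\|\cdot\|_+$, and that each of the two terms is negligible. Hence
$$K\Pi u=\Pi Ku+A[F,\Pi]u-A^2[G,\Pi]u$$
is negligible in $\|\cdot\|_-$. The cutoff $\theta$ has a negligible effect on $\Pi u$, so both pieces are quasimodes.

Up to negligible errors, the two scalar products are the weighted pairings of $(1-\Pi)u$ with $w^{-1}\Pi u$ and with $-w^{-1}(\partial_z-gA)^2\Pi u$. These are sums of terms $\langle A^l(1-\Pi)X\Pi u,u\rangle$ with $l\le2$, and so they are negligible. ∎

The fourth step: *level velocities*. Let $p(f,f')=\langle\partial_zf,\partial_zf'\rangle$.

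**Lemma 3.** *For almost every $s$, the form $p$ is a multiple $v(E)$ of the scalar product on each eigenspace. Moreover, if $\psi$ is a normalized eigenstate with eigenvalue $E\in[k^2,4k^2]$ and $f$ is a quasimode at $E$, then*
$$p(\psi,f)=v(E)\langle\psi,f\rangle+O(k^{-\infty}).\tag{4}$$

*Proof.* The family $H_s$ is analytic of type (B), so its eigenvalues and eigenstates form analytic branches [18]. They satisfy $0\le dE/ds=p(\psi,\psi)\le E/s$. Discard the countably many $s$ at which non-identical branches meet. First-order perturbation theory then gives the first claim.

Let $\Phi_M(s)=E_1+\dots+E_M$ be the sum of the lowest $M$ eigenvalues. It is the minimum of the trace of the form of $H_s$ over $M$-dimensional subspaces, so it is concave in $s$. Also $0\le\Phi_M'\le\Phi_M/s\le CM^{5/3}$. Thus $\sum_MM^{-3}\int_I|\Phi_M''|\,ds<\infty$. For almost every $s$ it follows that $|\Phi_M''(s)|\le C_sM^3$ for all $M$.

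When $E_M<E_{M+1}$, second-order perturbation theory gives
$$-\Phi_M''=2\sum_{i\le M<j}\frac{|p(\psi_i,\psi_j)|^2}{E_j-E_i}.$$
Given $E_i<E_j$, take $M$ to be the last index with $E_M=E_i$. Since $M\le CE_i^{3/2}$, we get, in any eigenbasis,
$$|p(\psi_i,\psi_j)|^2\le C_sE_i^{9/2}(E_j-E_i).$$

Now replace $f$ by its projection on $[E-1,E+1]$, which involves $O(k^3)$ states. Then
$$|p(\psi,f)-v(E)\langle\psi,f\rangle|\le Ck^{9/2}\sum_j|E_j-E|^{1/2}|\langle f,\psi_j\rangle|\le Ck^6\big(\|(H-E)f\|\,\|f\|\big)^{1/2},$$
which is negligible. ∎

The next estimate says that a quasimode with small velocity lies near the plane. It is the only place where (B) is used.

**Lemma 4.** *Every quasimode satisfies*
$$\|f\|+\|z^m\nabla_xf\|+k\|z^mf\|\le C\|\partial_zf\|+O(k^{-\infty}).\tag{5}$$

*Proof.* We may take $f$ real and spectrally projected as above, and rescale $z$ so that $s=1$. The bound on $\|f\|$ is Poincaré's inequality in $z$. For a smooth function $a$,
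$$\int a\,(|\nabla f|^2-Ef^2)=\tfrac12\int f^2\Delta a+O(k^{-\infty}).\tag{6}$$
For a smooth vector field $Y$, Rellich's identity on a Lipschitz domain [19] states
$$\int_{\partial\Omega}(Y\cdot\nu)|\partial_\nu f|^2=\int_\Omega\Big(2(Y\cdot\nabla f)\Delta f+2\sum_{i,j}\partial_iY_j\,\partial_if\,\partial_jf-(\operatorname{div}Y)|\nabla f|^2\Big).$$
Take $Y=(z^{2m}x,-C_*z)$. By (B), $Y\cdot\nu\le0$ if $C_*$ is large. The first term on the right is $E\int f^2\operatorname{div}Y$, up to a negligible error. Using (6) with $a=\operatorname{div}Y$, we find
$$\int\Big(z^{2m}|\nabla_xf|^2+2mz^{2m-1}(x\cdot\nabla_xf)\,\partial_zf-C_*|\partial_zf|^2\Big)\le C\|f\|^2+O(k^{-\infty}).$$
The Cauchy–Schwarz inequality gives the bound on $\|z^m\nabla_xf\|$. Then (6) with $a=z^{2m}$ gives the bound on $k\|z^mf\|$. ∎

The fifth step: *localization*. Let $\Gamma\ge4$ be a constant, to be fixed shortly. Call $E$ *shielded* if it has a barrier in $[W,2W]$ and another in $[\Gamma W,2\Gamma W]$. Let $t_1$ and $t_2$ be their midpoints.

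For an eigenstate with shielded eigenvalue, put $\psi_{\rm in}=\psi^{<t_1}$ and $\psi_{\rm out}=\psi^{>t_2}$. Lemmas 2 and 3 give
$$\|\partial_zf\|^2=v(E)\|f\|^2+O(k^{-\infty})\qquad\text{for both }f=\psi_{\rm in}\text{ and }f=\psi_{\rm out}.\tag{7}$$
We claim that, with a constant $C_0\ge1$ independent of $\Gamma$,
$$\|\partial_z\psi_{\rm in}\|^2\le C_0W\|\psi_{\rm in}\|^2+O(k^{-\infty}),\tag{8}$$
$$\Gamma W\|\psi_{\rm out}\|^2\le C_0\|\partial_z\psi_{\rm out}\|^2+O(k^{-\infty}).\tag{9}$$
We omit negligible terms in proving these.

For (8), let $u_1=\Pi_{[0,t_1]}u$. Since $T\le2W$ on this spectral subspace, $\|\partial_zu_1\|\le C\sqrt W\|u_1\|$. By Lemma 1(a) and the gradient bound for quasimodes, $\|gAu_1\|\le Ck\zeta^{2m-1}\|u_1\|$, which is smaller.

For (9), let $u_2=(1-\Pi_{[0,t_2]})u$. It agrees with $\theta\,\mathcal U\psi_{\rm out}$ up to a negligible error in $H^1$. Since $T\ge\Gamma W$ on this spectral subspace,
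$$\Gamma W\|u_2\|^2\le C\big(\|\partial_zu_2\|^2+k^2\|z^mu_2\|^2\big).$$
As $|g|\le C|z|^m$, (5) bounds the right side by $C\|\partial_z\psi_{\rm out}\|^2$. It also gives this bound for $k^2\|(1-\theta)\psi_{\rm out}\|^2$, and $\Gamma W\le k^2$ for large $k$. This proves (9).

Now fix $\Gamma=4C_0^2$ and define
$$\Sigma_k=\{E\in[k^2,4k^2):\ E\text{ is a shielded eigenvalue and }v(E)\le2C_0W\}.$$
If $E\in\Sigma_k$, then (7) and (9) force $\psi_{\rm out}$ to be negligible in $L^2$, and hence in $H^1$. So
$$\psi=\psi^{<t_2}+O(k^{-\infty}).\tag{10}$$
Together with Lemma 1(a) and $\|\partial_z\psi\|^2=v(E)$, this proves Theorem 1(ii). In the other direction, (7) and (8) give, for large $k$,
$$E\in[k^2,4k^2)\text{ shielded and }\|\psi_{\rm in}\|\ge k^{-3}\ \Longrightarrow\ E\in\Sigma_k.\tag{11}$$

The sixth step: *counting*. We use Courant's form of Weyl's law, which holds for bounded Lipschitz domains [20]:
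$$\#\{j:\lambda_j\le\lambda\}=\frac{|D|}{4\pi}\lambda+O(\sqrt\lambda\log\lambda).$$
In particular, an interval of length $2k$ in $[0,5k^2]$ contains $O(k\log k)$ of the $\lambda_j$.

Consider the pairs $(j,n)$ with $\lambda_j\in[2k^2,3k^2]$ and $1\le n\le c_0N$. Their number is of order $k^2N$. Let $e=e_{jn}(s)$ be the $n$th eigenvalue of $-s\partial_z^2+\lambda_jw$ on $L^2(\mathbb T,dz)$, with normalized eigenfunction $\chi_{jn}$. Then $T_e\chi_{jn}=(e-\lambda_j)\chi_{jn}$. The products $\varphi_j\chi_{jn}$ are orthonormal for the measure $dy\,dz$.

Trial functions supported in $|z|\le a\zeta$ give $e-\lambda_j\le C(c_0^2a^{-2}+a^{2m})W$. Choosing $a$ and then $c_0$ small, we obtain
$$0\le e-\lambda_j\le W/16,\qquad 0\le de/ds\le W/(16s).$$

We next show that most of these levels are shielded. Let $\tau_l(E,s)$ be the $l$th eigenvalue of $T_E$. The Hellmann–Feynman formula gives $0\le\partial_E\tau_l\le1$ and $\partial_s\tau_l=\int|\chi_l'|^2dz$. Thus $\tau_l(e(s),s)$ increases with $s$. On the $s$-interval where it lies in $[W/2,3\Gamma W]$, Lemma 1(a) gives, almost everywhere,
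$$\frac d{ds}\big(\tau_l(e(s),s)-e(s)\big)\ge\frac W{8s}-\frac W{16s}=\frac W{16s}.$$
For given $l$ and $i$, the two conditions
$$\tau_l(e,s)\in[W/2,3\Gamma W],\qquad |e-\tau_l(e,s)-\lambda_i|<3\delta\tag{12}$$
therefore hold on a set of $s\in I$ of measure $O(\delta/W)$.

Only $O(N)$ indices $l$ can occur. Only $O(k\log k)$ indices $i$ can occur, because (12) implies $|\lambda_i-\lambda_j|\le4\Gamma W\le k$. By (1), the integral over $I$ of the number of solutions $(l,i)$ of (12) is $O(Nk^{-4\varepsilon}\log k)$.

Call $(j,n)$ *good* at $s$ if (12) has fewer than $Nk^{-2\varepsilon}/3$ solutions. By Markov's inequality, each pair is bad on a set of measure $O(k^{-2\varepsilon}\log k)$. The same bound then holds for the set of $s$ at which more than half of the pairs are bad. It is summable over dyadic $k$. By the Borel–Cantelli lemma, for almost every $s$ and all large $k$, at least half of the pairs are good.

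Let $(j,n)$ be good and $|E-e|\le\delta$. Every resonant eigenvalue of $T_E$ in $[W,2\Gamma W]$ gives a solution of (12). Each of $[W,2W]$ and $[\Gamma W,2\Gamma W]$ contains at least $Nk^{-2\varepsilon}/2$ disjoint closed intervals of length $k^{2\varepsilon}\omega$. Hence $E$ is shielded.

For this good pair put
$$f_0=\mathcal U^{-1}\theta(\varphi_j\chi_{jn}),\qquad f=\mathcal U^{-1}\theta J(\varphi_j\chi_{jn}).$$
Then $\|f_0\|\to1$ and $\|f-f_0\|=O(\beta)$. At energy $e$, (3) and Lemma 1 give $\|KJ(\varphi_j\chi_{jn})\|_-=O(\eta)$. Testing against functions in $H_0^1(\Omega)$, we deduce
$$\sum_i\frac{(E_i-e)^2}{1+E_i/k^2}\,|\langle f,\psi_i\rangle|^2\le C\eta^2 .$$
Since $\eta/\delta\to0$, all but $o(1)$ of the weight of $f_0$ lies on states with $|E_i-e|\le\delta$. Among these, the states with $|\langle\psi_i,f_0\rangle|<k^{-2}$ carry total weight $O(1/k)$.

Let $\psi$, with eigenvalue $E$, be one of the remaining states. We have $\|(T_E-T_e)\chi_{jn}\|\le C\delta\zeta^{2m}$. So $\chi_{jn}$ is within $O(\delta k^{-2})$ of the spectral subspace $[0,W/2]$ of $T_E$. Lemma 1(c) with $X=w^{-1}$ now gives
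$$k^{-2}\le|\langle\psi,f_0\rangle|\le C\|\psi_{\rm in}\|+o(k^{-2}).$$
By (11), $\psi\in S_k$.

Thus $\sum_{\psi\in S_k}|\langle\psi,f_0\rangle|^2\ge1/2$ for every good pair. Summing over the good pairs and applying Bessel's inequality to each $\psi$, we obtain $\#S_k\ge ck^2N$. This is the lower bound in Theorem 1(i).

The last step: *distribution inside the plane*. We need the following variant of the standard convexity proof of quantum ergodicity [1,3]. Let $U\subset\mathbb R^d$ be a bounded Lipschitz domain, and let $P_k$ project on its Dirichlet eigenvalues below $5k^2$. Call a sequence of density matrices $\rho_k$ on $L^2(U)$ *diffuse* if, for every $\gamma>0$ and all large $k$, the matrix $\rho_k$ is within $\gamma$ in trace norm of an operator $\rho'_k$ with $0\le\rho'_k\le C_\gamma k^{-d}P_k$.

**Lemma 5.** *For a diffuse sequence, every weak limit of $a\mapsto\operatorname{tr}(\rho_k\mathrm{Op}(a))$ is a probability measure absolutely continuous with respect to the Liouville measure of $U$. Suppose also that $U$ is ergodic, and that $\rho_k$ is within $o(1)$ in trace norm of a mixture of unit vectors, each spectrally supported within a uniform distance $o(k)$ of some energy in $[k^2,4k^2]$. Then the limit is the Liouville measure.*

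*Proof.* By the local Weyl law, $k^{-d}\operatorname{tr}(P_k\mathrm{Op}(a))$ tends to a fixed multiple of the Liouville integral of $a$. Compact operators contribute nothing to these limits, and $\mathrm{Op}(a)$ is nonnegative modulo compact operators when $a\ge0$. Hence every limit of the $\rho'_k$ is a positive measure with bounded density. A limit $\mu$ of the $\rho_k$ has mass one, and for every $\gamma$ it is within $\gamma$ in total variation of such a measure. This proves the first claim.

Fix $t$. The interior phase points whose orbits have only regular transversal reflections up to time $t$, and end in the interior, form an open set of full measure. For symbols supported in this set, Egorov's theorem for $e^{it\sqrt{-\Delta}}$ holds modulo compact operators [2,3]. It involves only the smooth pieces of the boundary met by those orbits. This propagator multiplies each vector of the mixture by a phase, up to $o(1)$. Since $\mu$ is absolutely continuous, it follows that $\mu$ is invariant under the flow. Ergodicity then identifies it. ∎

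For a nonempty $S\subset S_k$, define on $L^2(D)$
$$\rho_S=\frac1{\#S}\sum_{\psi\in S}\int|u(\cdot,z)\rangle\langle u(\cdot,z)|\,dz,\qquad u=\theta\,\mathcal U\psi .$$
Its trace is $1$ up to a negligible error. By (10), Lemma 1(b) and (2),
$$\|(L-E)\Pi_{[0,t_2]}u\|_-\le C(W+k\beta+\eta)\le CW .$$
So projecting $u$ on $|L-E|\le k^\varepsilon W$ changes it by $O(k^{-\varepsilon})$. As $k^\varepsilon W=o(k)$, this verifies the spectral hypothesis of Lemma 5.

Next, $u$ is negligible outside $|z|\le C\zeta$, and $\|\partial_zu\|\le C\sqrt W$. Project $u$ on the first $\lfloor\Lambda N\rfloor$ Neumann modes of that $z$-interval, and apply $P_k$ in $y$. This changes $u$ by $O(1/\Lambda)+o(1)$. The states $\psi$ are orthonormal, so by Bessel's inequality the resulting operator satisfies
$$0\le\rho'_S\le\frac{\Lambda N}{\#S}\,P_k .$$
Taking traces, with $\Lambda$ large and fixed, gives $\#S_k\le Ck^2N$ and completes (i). The same bound shows that $\rho_S$ is diffuse whenever $S$ contains a fixed positive fraction of $S_k$.

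In the slab, $r=1+O(\zeta^{2m})$. Regarding $u$ as a function on $\mathbb R^3$, we therefore have $\|\psi-u\|=O(k\zeta^{2m})\to0$. With (ii), this gives
$$\mu_\psi(a)=\int\big\langle\mathrm{Op}(a|_{\mathcal R_z})\,u(\cdot,z),u(\cdot,z)\big\rangle\,dz+o(1).$$
Lemma 5 now proves (iii).

If $D$ is ergodic, fix a real $a$ and $c>0$. The states with $\mu_\psi(a)\ge\mu_D(a)+c$ cannot form a positive fraction of $S_k$ along a subsequence, since their mean would converge to $\mu_D$. A diagonal argument over a countable dense set of symbols gives (iv). Theorem 1 is proved. ∎

&nbsp;

We turn to the *ergodic example*. We need the fact that a bounded connected billiard is ergodic if it has finitely many strictly dispersing algebraic faces, convex edges, and solid angles bounded below.

This is the standard consequence of the local ergodic theorem [21, Theorem 4.4], in the form recalled in [22, §2]. That theorem concerns algebraic semi-dispersing billiards satisfying the Chernov–Sinai ansatz. It says that a sufficient phase point with at most one singularity on its orbit has a neighbourhood in a single ergodic component. With strictly dispersing faces, one regular collision makes an orbit sufficient, so the ansatz holds. Orbits with two singularities lie in a countable union of submanifolds of codimension two, which does not disconnect the phase space.

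Let $D_0$ be the bounded region enclosed by the four discs of radius $3/2$ centred at $(\pm2,0)$ and $(0,\pm2)$. It is an ergodic Sinai billiard, and its outer normal $n$ satisfies $y\cdot n\ge c>0$.

A *profile* is an even function $r$ on $[-2,2]$, nonincreasing in $|z|$ and smooth off a closed null set, with $r(2)=1$ and Lipschitz constant at most $1/10$. Put
$$\Omega(r)=\{(x,z):\ x\in r(z)D_0,\ |z|<1+|x|^2/10\}.$$
These domains are star-shaped with respect to a fixed small ball, and so they are Lipschitz. Uniformly close profiles give domains lying between nearby dilates of each other. Hence the Dirichlet resolvent depends norm-continuously on $(r,s)$.

Call $r$ *faceted* if it consists of finitely many quadratic pieces, on whose closures $r''>0$ and $0<|r'|<1/10$, and if $r'$ jumps downward at every break. Parametrize a lateral face by $(r(z)y(\ell),z)$, where $y(\ell)$ runs along an arc of $\partial D_0$. Its second fundamental form is diagonal, with entries proportional to $r\,y''\cdot n>0$ and $r''\,y\cdot n>0$. So the lateral faces are strictly dispersing, as are the two caps. All faces are algebraic and all edges are convex. These properties survive stretching, so $\Omega(r)_s$ is ergodic for every faceted $r$ and every $s$.

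Fix a sequence $a_1,a_2,\dots$ of smooth test symbols that is dense in $C_0(\mathbb R^3\times S^2)$. Start with any faceted $r_1$, with $s_1=1$ and $d_0=1$. Given a faceted $r_j$ and a parameter $s_j$, proceed as follows.

(i) *Secure approximate ergodicity.* Choose a time $t_j^*$ such that the averages of $a_1,\dots,a_j$ over $[0,t_j^*]$ differ from their Liouville means by less than $1/j$ in $L^2$. For $0<d_j<d_{j-1}/4$, let
$$\mathcal N_j=\{(r,s):\ r\text{ is a profile},\ r=r_j\text{ for }|z|\ge d_j,\ |s-s_j|\le d_j\}.$$
Almost every orbit segment of length $t_j^*$ stays at a positive distance from the equator and has finitely many regular reflections. Such a segment changes arbitrarily little within $\mathcal N_j$ as $d_j\to0$. By dominated convergence, the $L^2$ inequalities hold throughout $\mathcal N_j$ if $d_j$ is small. For $j>1$ we also require $\mathcal N_j\subset\mathcal O_{j-1}$, the open set produced at the preceding stage.

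(ii) *Create scars.* On $|z|\le d_j$, replace $r_j$ by $b_0-b_1z^{2m}$, matched continuously at $\pm d_j$, and call the result $\hat r_j$. Take $m$ so large that the exponent in Theorem 1 can exceed $5/2-1/j$. Take $b_1>0$ so small that the new slopes are less than $1/j$ and less than $|r_j'(d_j+)|$ in modulus.

The domain $\Omega(\hat r_j)$ satisfies (A) with $D=b_0D_0$. It satisfies (B), because $z\nu_z\ge c|z\hat r_j'(z)|$ on the lateral faces and $z\nu_z\ge c$ on the caps. Choose $s_{j+1}$ within $d_j/2$ of $s_j$ for which Theorem 1 holds.

For a sufficiently large $k_j$, every orthonormal eigenbasis then has more than $k_j^{5/2-1/j}$ states with eigenvalue in $(k_j^2/2,5k_j^2)$ and
$$|\mu_\psi(a_i)-\mu_{b_0D_0}(a_i)|<1/j\qquad(i\le j).\tag{13}$$
Indeed, if this failed for infinitely many dyadic $k$, the offending bases in the disjoint windows $[k^2,4k^2)$ could be combined into one basis contradicting Theorem 1. For $j>1$ we take $k_j>4k_{j-1}$.

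The property involves a finite part of the spectrum and strict inequalities. By resolvent continuity and compactness of the set of orthonormal bases in finite dimension, it holds on an open neighbourhood $\mathcal O_j$ of $(\hat r_j,s_{j+1})$.

(iii) *Restore dispersion.* On $|z|\le d_j$, replace the strictly concave function $\hat r_j$ by a fine symmetric polygonal interpolation with a node at $0$. On each segment add a small convex quadratic vanishing at the nodes. This gives a faceted $r_{j+1}$ with $(r_{j+1},s_{j+1})\in\mathcal O_j$, and with $|r'_{j+1}|<1/j$ on $|z|<d_j$.

The pairs $(r_j,s_j)$ converge to a pair $(r,s)$ that lies in every $\mathcal N_j$, and hence in every $\mathcal O_j$. The profile $r$ is piecewise quadratic away from $0$, and $r'(z)\to0$ as $z\to0$. This gives the description of the boundary and part (ii) of Theorem 2, with $D=r(0)D_0$.

The projection of a function on the flow-invariant functions is unchanged by time averaging. So the projection of $a_i$ is within $1/j$ of a constant for every $j\ge i$, and the flow in $\Omega(r)_s$ is ergodic. Apply Lemma 5, with $d=3$, to the normalized projection on any fixed positive fraction of the eigenstates in $[k^2,4k^2)$. The argument used for Theorem 1(iv) then gives part (i).

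Finally, the numbers $b_0$ of successive stages tend to $r(0)$. The states in (13) therefore converge to $\mu_D$, which gives part (iii). Theorem 2 is proved. ∎

&nbsp;

To conclude, 2D scars of the kind reported in [5] need not be a finite-energy effect. They can carry the entire weight of exact eigenstates, they can outnumber the states of the planar billiard by a power of $k$, and they can coexist with classical and quantum ergodicity.

The results have limits. The particular billiard of [5] has nonzero vertical curvature on its equator and does not satisfy (A), so we make no claim about the fate of its scars, on planes or on periodic orbits. We do not claim that the smooth billiards of Theorem 1 are ergodic, and the ergodic billiard of Theorem 2 has infinitely many faces. The cases $m\le3$, where the two inequalities in (1) are incompatible, are left open.
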